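# Finite representability of relation algebras is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite relation algebra has a representation on a finite set. This answers a question of Maddux, which is also Problem 18.18 of Hirsch and Hodkinson. The result holds already for symmetric integral algebras. Finite representability is also undecidable for every subsignature containing intersection and composition. By a separate construction, representability and finite representability are both undecidable for composition with union, or with demonic join, and the finite representation property fails. This answers a problem of Hirsch and Šemrl and refutes a conjecture of Šemrl.

## 1. Introduction

The signature of relation algebras is $\{0,1,-,\vee,\wedge,1',\breve{\ },;\}$. For a signature $\tau$ of operations on binary relations, a *representation* of a $\tau$-structure is an isomorphism onto a set of binary relations with the intended operations. It is *finite* if the base set is finite.

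Write $\mathrm{Rep}(\tau)$ and $\mathrm{FinRep}(\tau)$ for the problems of deciding whether a finite $\tau$-structure has a representation, respectively a finite one. The signature has the *finite representation property* (FRP) if these two problems have the same yes-instances.

### Previous results

Hirsch and Hodkinson [6] proved that representability of finite relation algebras is undecidable. The question for finite representations was asked by Maddux [13] and is Problem 18.18 in [7]. Hirsch, Jackson and Šemrl [9] record it as open, both for the full signature and for every subsignature containing $\{\wedge,\breve{\ },;\}$. A related result in finite model theory, not used here, is Grohe's theorem that the smallest finite model of a complete $k$-variable theory, $k\ge3$, has no size bound computable from its number of types [5].

Without converse, both problems are known to be undecidable for $\{\vee,\wedge,1',;\}$ (Hirsch–Jackson [8]), $\{\vee,\wedge,;\}$ (Neuzerling [14]), $\{-,;\}$ [9], and composition with both demonic lattice operations (Hirsch–Šemrl [10]).

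The representable algebras are not finitely axiomatisable for union and composition (Andréka; see [1]). Hirsch and Šemrl [10] proved the same for composition and demonic join,
$$R\sqcup S=(R\cup S){\restriction}_{\operatorname{dom}R\,\cap\,\operatorname{dom}S}.$$
They ask whether $\{\sqcup,;\}$ has the FRP, and note that this is also open for $\{\cup,;\}$. Šemrl [15, Conjecture 7] conjectured that every relation algebra subsignature containing neither $\{\wedge,;\}$ nor $\{-,;\}$ has the FRP.

### New results

A relation algebra is *symmetric* if every element is its own converse, and *integral* if $1'$ is an atom. A *Boolean group representation* has the form $a\mapsto\{(x,y):x+y\in\widehat a\}$, where the sets $\widehat a$, for atoms $a$, partition an $\mathbb F_2$-vector space.

**Theorem 1.** From a finite presentation of a group $\Gamma$ and a word $W$, one can compute a finite symmetric integral relation algebra $\mathfrak A$ such that:

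1. $W\ne1$ in $\Gamma$ $\iff$ $\mathfrak A$ is representable $\iff$ $\mathfrak A$ has a Boolean group representation.
2. $W\ne1$ in some finite quotient of $\Gamma$ $\iff$ $\mathfrak A$ has a finite representation $\iff$ $\mathfrak A$ has a finite Boolean group representation.

The condition on $W$ in (1) is undecidable by the Novikov–Boone theorem [2]. The condition in (2) is undecidable by Slobodskoi's theorem [16], stated in this form in [4, Theorem 2.1].

Thus **finite representability of finite relation algebras is undecidable**. So are representability over a group and over a finite group. It also follows that no computable function of the number of atoms bounds the size of a smallest finite representation.

**Theorem 2.** Let $\tau$ be a relation algebra subsignature containing $\wedge$ and $;$. Then $\mathrm{FinRep}(\tau)$ is undecidable. If $1'\in\tau$, then $\mathrm{Rep}(\tau)$ is undecidable too.

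By contrast, $\mathrm{Rep}(\wedge,;)$ is decidable [3].

**Theorem 3.** Let $\tau$ consist of composition, at least one of $\cup$ and $\sqcup$, and any of the following: $0$, $1$, $1'$, converse, reflexive-transitive closure, domain, range, antidomain. No decidable class of finite $\tau$-structures contains all the finitely representable ones and only representable ones. In particular, $\mathrm{Rep}(\tau)$ and $\mathrm{FinRep}(\tau)$ are undecidable. Moreover, $\tau$ does not have the FRP.

This includes the signatures of idempotent semirings, Kleene algebras and Kleene algebras with domain. Together with [9], Theorems 2 and 3 show that composition with *any one* of intersection, union and complement has an undecidable finite representation problem.

### Method

The algebra in Theorem 1 must be computed without knowing the finite quotient. But closing a group action under composition and converse reconstructs the whole acting group. We therefore store the action as bijections along the edges of a triangulated complex, and let each atom inspect these bijections on at most one triangle. On a single triangle, all actions look alike.

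Several ingredients have precedents. Slobodskoi's theorem was applied to representation problems in [8]. Reading a structure from the neighbourhood of one point occurs in [6], and random representations in [11]. Recording nontriviality by a central involution is familiar from solution groups [17].

## 2. Triangle systems

A *triangle system* $\Delta=(V,T,\varepsilon)$ consists of a finite nonempty set $V$, a set $T$ of three-element subsets covering $V$, and a map $\varepsilon:T\to\{0,1\}$. Members of $T$ are *triangles*. Their subsets are *faces*, and two-element faces are *edges*.

A *solution* consists of nonempty sets $\Omega_v$ for $v\in V$, each with a fixed-point-free involution $J$, and bijections $f_{uv}=f_{vu}^{-1}:\Omega_u\to\Omega_v$ for the edges $\{u,v\}$. These maps act on the right. They must commute with $J$ and satisfy
$$f_{uv}f_{vw}=f_{uw}J^{\varepsilon(t)}\qquad\text{for }t=\{u,v,w\}\in T.$$
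This condition does not depend on the ordering of $t$.

A solution is *finite* if all $\Omega_v$ are finite. It is *standard* if all $\Omega_v$ equal one $\mathbb F_2$-vector space $\Omega$ of dimension at least $4$, and $J$ is translation by a vector $j\ne0$. The maps $f_{uv}$ need not be linear.

**Lemma 4.** From $\Gamma$ and $W$ one can compute $\Delta$ with the following properties.

(a) If $\Delta$ has a solution, then $W\neq1$ in $\Gamma$. If it has a finite solution, then $W\ne1$ in a finite quotient.

(b) If $W\ne1$ in $\Gamma$, then $\Delta$ has a standard solution. If $W\neq1$ in a finite quotient, it has a finite standard solution.

*Proof.* Add generators $p,q$. Consider the equations $r=1$ for the nonempty relators $r$, the equations $aa^{-1}=1$ for all generators $a$, and
$$[p,q]=J,\qquad [W^{-1}pW,q]=1.$$
Each has the form $r=J^e$ with $r$ a nonempty word, which we do not reduce.

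Suppose these equations hold for permutations of a nonempty set that commute with a fixed-point-free involution $J$. Then $\Gamma$ acts on the set. The word $W$ acts nontrivially, since otherwise $J=1$.

Conversely, suppose $W\ne1$ in a quotient $G$. Put $\Omega=\mathbb F_2[G]\oplus\mathbb F_2\oplus\mathbb F_2$, with elements $(m,s,s')$. Let $G$ multiply $m$ on the right. Let $p$ add $1$ to $m$, let $q$ add to $s$ the coefficient of $1$ in $m$, and let $J$ add $1$ to $s$. All these maps commute with $J$, and $[p,q]=J$. The map $W^{-1}pW$ adds $W$ to $m$, so it commutes with $q$. Thus the equations hold. The space $\Omega$ has dimension at least $4$ and is finite if $G$ is.

It remains to triangulate the equations. Take a vertex $o$ and, for each generator $a$, a cycle $o,a',a'',o$. The word in an equation $r=J^e$ traces a closed walk $o=v_0,\ldots,v_n=o$ with $n\ge3$. For this equation add new vertices $c,u_0,\ldots,u_{n-1}$, put $u_n=u_0$, and add the triangles
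$$\{u_i,v_i,v_{i+1}\},\quad\{u_i,u_{i+1},v_{i+1}\},\quad\{c,u_i,u_{i+1}\}\qquad(0\le i<n).$$
Let $\varepsilon$ be $e$ on $\{c,u_{n-1},u_0\}$ and $0$ on the others.

Given a solution, let $a$ act on $\Omega_o$ as $f_{oa'}f_{a'a''}f_{a''o}$. The first two families of triangles give
$$f_{v_iv_{i+1}}=f_{v_iu_i}f_{u_iu_{i+1}}f_{u_{i+1}v_{i+1}}.$$
The third gives $f_{u_0u_1}\cdots f_{u_{n-1}u_0}=J^e$. Hence $r$ acts as $J^e$, proving (a).

Given permutations satisfying the equations, put $f_{oa'}=a$ and $f_{a'a''}=f_{a''o}=1$. For each equation write $g_i=f_{v_iv_{i+1}}$ and set
$$f_{u_iv_i}=1,\qquad f_{u_iv_{i+1}}=f_{u_iu_{i+1}}=g_i,\qquad f_{cu_i}=g_0\cdots g_{i-1}\qquad(0\le i<n).$$
These edges are distinct. The condition on $\{c,u_{n-1},u_0\}$ is $r=J^e$, and the other conditions hold identically. This proves (b). ∎

## 3. A relation algebra from two partitions

Let $A$ be an $\mathbb F_2$-vector space. Let $\mathcal R$ and $\mathcal C$ be finite partitions of $A$ with $\{0\}\in\mathcal R$. Let $\mathcal G$ be the group of permutations $g$ of $A$ such that $g(a)+g(b)$ and $a+b$ always lie in the same member of $\mathcal R$. It contains the translations. Assume:

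- **(A1)** The stabiliser of $0$ in $\mathcal G$ is transitive on each member of $\mathcal R$.
- **(A2)** For $R\in\mathcal R$ and $C\in\mathcal C$, the sumset $R+C$ is a union of members of $\mathcal C$.

Define $\mathfrak A(\mathcal R,\mathcal C)$ to have as atoms the formal disjoint union of $\mathcal R$ and $\mathcal C$. All atoms are self-converse, and $1'=\{0\}\in\mathcal R$. For atoms $\alpha,\beta,\gamma$, declare $\alpha\le\beta;\gamma$ exactly when

- all three belong to $\mathcal C$; or
- exactly zero or two belong to $\mathcal C$, and $\alpha\cap(\beta+\gamma)\ne\emptyset$.

**Lemma 5.** $\mathfrak A(\mathcal R,\mathcal C)$ has a Boolean group representation, finite if $A$ is finite. In particular it is a symmetric integral relation algebra.

*Proof.* We first find a nonzero $\mathbb F_2$-space $I$ and elements $g_i\in\mathcal G$, for $i\in I\setminus\{0\}$, with this property:

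$(\ast)$ For all $i\ne0$ and $g,g'\in\mathcal G$, some $k\notin\{0,i\}$ has $g_k=g$ and $g_{i+k}=g'$.

If $A$ is finite, take $|I|=2^d$ and choose the $g_i$ uniformly and independently. For fixed $i$ there are $2^{d-1}-1$ disjoint pairs $\{k,i+k\}$ to try. The failure probability is therefore at most
$$2^d|\mathcal G|^2\bigl(1-|\mathcal G|^{-2}\bigr)^{2^{d-1}-1},$$
which is less than $1$ for all large $d$.

If $A$ is infinite, take $|I|=|\mathcal G|=\kappa$ and meet the $\kappa$ requirements by transfinite recursion. At each stage fewer than $\kappa$ values have been assigned, so an unused pair $\{k,i+k\}$ is available. Assign any remaining values arbitrarily.

Partition $B=I\times A$ into the nonempty sets
$$\widehat R=\{0\}\times R,\qquad \widehat C=\{(i,a):i\ne0,\ g_i(a)\in C\}.$$
For $p\in\widehat\alpha$, we must show that $p\in\widehat\beta+\widehat\gamma$ if and only if $\alpha\le\beta;\gamma$. If exactly one of the atoms is in $\mathcal C$, both statements are false, as the $I$-coordinates show. Up to exchanging $\beta$ and $\gamma$, four cases remain.

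1. *All three atoms are in $\mathcal R$.* The set $\beta+\gamma$ is invariant under the stabiliser of $0$. By (A1), it contains $\alpha$ if it meets $\alpha$.

2. *$\alpha\in\mathcal R$ and $\beta,\gamma\in\mathcal C$.* Write $p=(0,a)$. Then $p\in\widehat\beta+\widehat\gamma$ means that $g_i(b)\in\beta$ and $g_i(a+b)\in\gamma$ for some $i\ne0$ and some $b$. The sum of these two elements lies in $\alpha$, so $\alpha\le\beta;\gamma$. Conversely, suppose $c\in\beta$, $c'\in\gamma$ and $c+c'\in\alpha$. By (A1) and a translation, some $g\in\mathcal G$ sends $(0,a)$ to $(c,c')$. By $(\ast)$, $g=g_i$ for some $i$. Take $b=0$.

3. *$\alpha,\gamma\in\mathcal C$ and $\beta\in\mathcal R$.* Write $p=(i,a)$. We need $b$ with $a+b\in\beta$ and $g_i(b)\in\gamma$. Such a $b$ exists exactly when $g_i(a)\in\beta+\gamma$. By (A2), this holds exactly when $\alpha$ meets $\beta+\gamma$.

4. *All three atoms are in $\mathcal C$.* Write $p=(i,a)$. Choose $g,g'$ with $g(0)\in\beta$ and $g'(a)\in\gamma$, and take $k$ from $(\ast)$. Then $p=(k,0)+(i+k,a)\in\widehat\beta+\widehat\gamma$. ∎

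## 4. The algebra of a triangle system

Fix $\Delta$, and suppose for now that it has a standard solution $(\Omega,j,f)$. We construct partitions satisfying (A1) and (A2), and show that the resulting algebra can be computed from $\Delta$ alone.

### 4.1 Patterns

For $x\in\Omega$, let $[x]$ be $0$ if $x=0$, be $1$ if $x=j$, and be $*$ otherwise. Let $\Sigma$ be the group of permutations of $\Omega$ commuting with $J$. It preserves $[x+y]$. By matching up the two-element orbits of $J$, we obtain:

**(H)** Two finite tuples with the same values $[x_a+x_b]$ lie in the same $\Sigma$-orbit. Any six points can be moved by $\Sigma$ into a fixed four-dimensional subspace containing $j$.

For a face $\sigma$, the *pattern* of $x\in\Omega^\sigma$ is the function
$$\{u,v\}\longmapsto[x_uf_{uv}+x_v]$$
on the edges in $\sigma$. The value is symmetric in $u$ and $v$.

On a single face, the maps $f_{uv}$ can be removed by a change of coordinates. For a triangle $t$, fix an ordering $u,v,w$ and put
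$$y_u=x_uf_{uv}f_{vw},\qquad y_v=x_vf_{vw},\qquad y_w=x_w.$$
The pattern becomes
$$[y_u+y_v],\qquad[y_v+y_w],\qquad[y_u+y_w+\varepsilon(t)j].\tag{1}$$
For an edge use $y_u=x_uf_{uv}$ and $y_v=x_v$. Smaller faces need no change. In these coordinates, (H) says that the tuples with a given pattern form one orbit of the diagonal action of $\Sigma$. This has three consequences.

**(P1)** The set of patterns occurring on $\sigma$ is independent of the solution, and is computable by working in $\mathbb F_2^4$.

**(P2)** If $\gamma$ occurs on $\sigma$ and $\delta\subseteq\sigma$, every tuple on $\delta$ with pattern $\gamma|_\delta$ extends to a tuple on $\sigma$ with pattern $\gamma$. Indeed, take any tuple with pattern $\gamma$ and, in the new coordinates for $\sigma$, move its $\delta$-part onto the given tuple using (H).

**(P3)** Let $\delta$ be a face, $x\in\Omega^\delta$, $\gamma'$ a pattern on $\delta$, and $\rho:\delta\to\{0,1,*\}$. Consider the assertion:

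> Some $x'\in\Omega^\delta$ has pattern $\gamma'$ and satisfies $[x_v+x'_v]=\rho(v)$ for all $v\in\delta$.

Its truth depends only on $\gamma'$, $\rho$ and the pattern of $x$, and is computable from these and $\Delta$. To see this, make the same change of coordinates in $x$ and $x'$. It preserves each $[x_v+x'_v]$. The assertion is now invariant under $\Sigma$ and involves at most six points, so (H) applies.

### 4.2 The partitions

Let $H$ be the vector space of subsets of $T$ under symmetric difference. Let $T_v$ be the set of triangles containing $v$. The subsets of $T_v$ of even size form a subspace $H_v$, and those of odd size form a coset $O_v$ of $H_v$. Put
$$d(h)=\{v:h\in H_v\},\qquad s(h)=\{v:h\in O_v\}.$$
Each $s(h)$ is a face: it is empty if $h=0$, and is contained in every triangle of $h$ otherwise. Also $s(\{t\})=t$ and $d(0)=V$. Since $O_v$ is a coset of $H_v$,
$$d(h+h')\cap s(h')=s(h)\cap s(h').\tag{2}$$

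Let $A=H\times\Omega^V$. Let $\mathcal R$ and $\mathcal C$ consist respectively of the sets
$$R(k,\rho)=\{(k,x):[x_v]=\rho(v)\text{ for all }v\in d(k)\},$$
$$C(h,\gamma)=\{(h,x):x|_{s(h)}\text{ has pattern }\gamma\}.$$
Here $\rho:d(k)\to\{0,1,*\}$ is arbitrary, and $\gamma$ is a pattern occurring on $s(h)$. Note that $R(0,0)=\{0\}$.

*Proof of (A1).* Choose $\pi_{v,K}\in\Sigma$ for every vertex $v$ and every coset $K$ of $H_v$. The map
$$(h,x)\longmapsto\bigl(h,(x_v\pi_{v,h+H_v})_{v\in V}\bigr)$$
belongs to $\mathcal G$. This is because the class of $(h,x)+(h',x')$ records $[x_v+x'_v]$ only when $h+H_v=h'+H_v$.

Now let $(k,x)$ and $(k,x')$ lie in the same member of $\mathcal R$. If $k\in H_v$, choose $\pi_{v,H_v}$ fixing $0$ and sending $x_v$ to $x'_v$, using (H). Otherwise take $\pi_{v,H_v}=1$ and let $\pi_{v,k+H_v}$ send $x_v$ to $x'_v$. The resulting map fixes $0$ and sends $(k,x)$ to $(k,x')$.

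*Proof of (A2).* Let $(h,x)\in C(h,\gamma)$. It lies in $R(k,\rho)+C(h',\gamma')$ exactly when $k=h+h'$ and some $x'\in\Omega^V$ satisfies:

- $x'|_{s(h')}$ has pattern $\gamma'$;
- $[x_v+x'_v]=\rho(v)$ for all $v\in d(k)$.

Put $\delta=d(k)\cap s(h')$. Once suitable coordinates on $\delta$ are chosen, those in $s(h')\setminus\delta$ can be supplied by (P2). Those in $d(k)\setminus\delta$ can be chosen one at a time. So $x'$ exists exactly when the assertion in (P3) holds for $x|_\delta$, $\gamma'|_\delta$ and $\rho|_\delta$.

By (2), $\delta\subseteq s(h)$. Hence $x|_\delta$ has pattern $\gamma|_\delta$, and the answer is the same throughout $C(h,\gamma)$. This proves (A2).

*Computability.* By (P1), the names of the atoms are computable from $\Delta$. By the preceding argument and (P3), so are the allowed triples with two atoms in $\mathcal C$. Triples with no atom in $\mathcal C$ can be tested coordinate by coordinate in $\mathbb F_2^4$.

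These finite computations make sense for every triangle system, whether or not it has a solution. They define a finite algebra $\mathfrak A_\Delta$ in the relation algebra signature. Whenever a standard solution exists, $\mathfrak A_\Delta\cong\mathfrak A(\mathcal R,\mathcal C)$.

### 4.3 Distinguished elements

For vertices $v$ and edges $\{u,v\}$, define
$$\begin{aligned}
E_v&=\bigvee\{R(k,\rho):v\in d(k),\ \rho(v)=0\},\\
U_v&=\bigvee\{C(h,\gamma):v\in s(h)\},\\
F_{uv}=F_{vu}&=\bigvee\{C(h,\gamma):u,v\in s(h),\ \gamma(\{u,v\})=0\}.
\end{aligned}$$
Let $J_v=R(0,\rho)$, where $\rho$ is $1$ at $v$ and $0$ elsewhere.

Call $\mathfrak A_\Delta$ *good* if it is a symmetric integral relation algebra and the following hold for all vertices, edges and triangles $t=\{u,v,w\}$, in every ordering.

- **(L1)** $1'\le E_v=E_v;E_v$ and $1'\le U_v;U_v$.
- **(L2)** $J_v;J_v=1'$, $\ J_v\wedge E_v=0$, $\ U_v;J_v=U_v$, and $J_v\le E_u$ for $u\ne v$.
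- **(L3)** $F_{uv};E_u=U_u$, $\ (F_{uv};F_{uv})\wedge E_u\le E_v$, and $F_{uv};J_u;J_v=F_{uv}$.
- **(L4)** $(F_{uv}\wedge F_{vw});E_u=U_u$ and $(F_{uv}\wedge F_{vw});J_w^{\varepsilon(t)}\le F_{uw}$.

Goodness is decidable.

**Proposition 6.** If $\Delta$ has a standard solution, then $\mathfrak A_\Delta$ is good and has a Boolean group representation. The representation can be taken finite if the solution is finite.

*Proof.* By Lemma 5, only (L1)–(L4) need checking. Viewed as subsets of $A$, the element $E_v$ is the subspace $\{(k,x):k\in H_v,\ x_v=0\}$, and $U_v=O_v\times\Omega^V$. The element $J_v$ is the single vector with $j$ in coordinate $v$ and zero elsewhere. Finally,
$$F_{uv}=\{(h,x):h\in O_u\cap O_v,\ x_v=x_uf_{uv}\}.$$
Composition with a join of $\mathcal R$-atoms is given by sumsets. So (L1), (L2) and the last part of (L3) are immediate. The last part of (L4) is the triangle equation.

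Since $O_u+H_u=O_u$, we have $F_{uv}+E_u\subseteq U_u$. Conversely, let $(h,x)\in U_u$ and let $t=\{u,v,w\}$ be a triangle. Choose $x'$ with
$$x'_u=x_u,\qquad x'_v=x_uf_{uv},\qquad x'_w=x'_vf_{vw}.$$
Then $(\{t\},x')\in F_{uv}\cap F_{vw}$, and it differs from $(h,x)$ by an element of $E_u$. This proves the first parts of (L3) and (L4).

An atom below $(F_{uv};F_{uv})\wedge E_u$ contains a sum $(h,x)+(h',x')$ of two elements of $F_{uv}$ with $x_u=x'_u$. Then $x_v=x'_v$ and $h+h'\in H_v$. So the atom meets $E_v$, and hence lies below it. ∎

## 5. Recovering a solution

We state the converse under weak hypotheses, for use in Section 6.

**Lemma 7.** Let $\mathfrak A_\Delta$ be good and $X\neq\emptyset$. Suppose $\theta:\mathfrak A_\Delta\to\mathcal P(X^2)$ preserves $0,\wedge,1',;$ and every $\theta(E_v)$ is symmetric. Then $\Delta$ has a solution, finite if $X$ is finite.

*Proof.* We omit $\theta$ from the notation. Composition is commutative in a symmetric relation algebra. Each $E_v$ is an equivalence relation on $X$. Each $J_v$ is an involutive permutation, because $J_v;J_v$ is the identity. By (L1) and (L3), $U_v;E_v=U_v$ and $F_{uv}\le U_v$.

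Fix $z\in X$. For an element $a$, put
$$a^+=\{p:(z,p)\in a\},\qquad a^-=\{p:(p,z)\in a\}.$$
The set $X_v=U_v^+\cap U_v^-$ is a union of $E_v$-classes, and is nonempty by (L1). Let $\Omega_v=X_v/E_v$. By (L2) and commutativity, $J_v$ induces a fixed-point-free involution $J$ of $\Omega_v$.

Let $\{u,v\}$ be an edge and $K\in\Omega_u$. Since $F_{uv};E_u=E_u;F_{uv}=U_u$, the class $K$ meets both $F_{uv}^+$ and $F_{uv}^-$. For $p\in K\cap F_{uv}^+$ and $q\in K\cap F_{uv}^-$,
$$(q,p)\in(F_{uv};F_{uv})\wedge E_u\le E_v.$$
Hence $K\cap(F_{uv}^+\cup F_{uv}^-)$ lies in a single $E_v$-class $K'$. This class meets both $U_v^+$ and $U_v^-$, so it belongs to $\Omega_v$. Define $Kf_{uv}=K'$. The same construction gives $K'f_{vu}=K$. The last part of (L3), together with $J_u\le E_v$ and $J_v\le E_u$, shows that $f_{uv}$ commutes with $J$.

Let $t=\{u,v,w\}$ and $K\in\Omega_u$. By (L4), there is $p\in K\cap F_{uv}^+\cap F_{vw}^+$. Then $Kf_{uv}f_{vw}$ is the $E_w$-class of $p$. By (L2) and (L4), the point $pJ_w^{\varepsilon(t)}$ lies in $K\cap F_{uw}^+$. Therefore $Kf_{uw}=Kf_{uv}f_{vw}J^{\varepsilon(t)}$. ∎

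**Proof of Theorem 1.** Compute $\Delta$ by Lemma 4, and then $\mathfrak A_\Delta$. If it is good, output it. Lemma 4(b) and Proposition 6 give the required Boolean group representations. Any representation satisfies the hypotheses of Lemma 7, so Lemma 4(a) gives the converses.

If $\mathfrak A_\Delta$ is not good, then $\Delta$ has no standard solution, so $W=1$ in $\Gamma$. In this case output a fixed finite nonrepresentable symmetric integral relation algebra. Such algebras exist by Lyndon [12]. ∎

## 6. Signatures with intersection

We prove Theorem 2. We may assume that $\mathfrak A_\Delta$ is good, since otherwise we know that $W=1$.

### 6.1 Adding the quotient sets

Add an index $\bullet$ to $V$ and put $E_\bullet=1'$. Let $\mathfrak B$ consist of the matrices $(a_{uv})$ over $\mathfrak A_\Delta$, indexed by $V\cup\{\bullet\}$, such that $a_{uv}=E_u;a_{uv};E_v$. In any relation algebra, the elements satisfying such an equation for reflexive equivalence elements form a Boolean subalgebra.

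Give $\mathfrak B$ entrywise Boolean operations, matrix multiplication, transposition as converse, and identity $\operatorname{diag}(E_u)$. The representation of $\mathfrak A_\Delta$ on $B$ from Lemma 5 induces a representation of $\mathfrak B$ on the disjoint union
$$Y=\coprod_{u\in V\cup\{\bullet\}}B/E_u.$$

**Lemma 8.** Suppose $X\ne\emptyset$ and $\theta:\mathfrak B\to\mathcal P(X^2)$ preserves $0,\wedge,1',;$. Then $\Delta$ has a solution, finite if $X$ is finite.

*Proof.* Identify $\mathfrak A_\Delta$ with the matrices supported at $(\bullet,\bullet)$, and let $e$ be its identity. Since $e\le1'$ and $1;e;1=1$ in $\mathfrak B$, the relation $\theta(e)$ is the identity on a nonempty set $X'$. Thus $\theta$ restricts to a map $\mathfrak A_\Delta\to\mathcal P(X'^2)$ preserving $0,\wedge,1',;$.

Let $p$ and $q$ have the single nonzero entry $E_v$, at $(\bullet,v)$ and $(v,\bullet)$ respectively. Then $p;q=E_v\ge e$ and $q;p\le1'$. If $(x,y)\in\theta(E_v)$, there are $m,m',m''$ with
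$$x\,p\,m\,q\,y,\qquad x\,p\,m'\,q\,x,\qquad y\,p\,m''\,q\,y.$$
From $q;p\le1'$ we get $m'=m=m''$. Hence $y\,p\,m\,q\,x$, so $\theta(E_v)$ is symmetric. Apply Lemma 7. ∎

Now take any $\{\wedge,1',;\}$-representation of $\mathfrak B$. It sends $0$ to a proper subset of the identity. Since $0;a=a;0=0$, a point with a $0$-loop is related to no other point. Deleting these points gives a map as in Lemma 8.

Consequently, if $\tau\supseteq\{\wedge,1',;\}$, the $\tau$-reduct of $\mathfrak B$ is representable exactly when $W\ne1$. This proves the second assertion of Theorem 2.

### 6.2 Removing the identity from the signature

Write $0'=-1'$. Define a finite algebra $\mathfrak D$ with atoms $1'_Z$, $0'_Z$, and
$$a^{=},\quad a^{\ne},\quad a^{\to},\quad a^{\gets}\qquad(a\text{ an atom of }\mathfrak B).$$
Extend the four superscripts to all of $\mathfrak B$ by joins. The identity is $(1')^=\vee1'_Z$. Converse fixes $1'_Z$ and $0'_Z$, replaces $a$ by its converse, and exchanges the two arrows.

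Writing $ab$ for composition in $\mathfrak B$, set
$$\begin{aligned}
a^=;b^=&=(ab)^=, & a^=;b^{\ne}=a^{\ne};b^=&=(ab)^{\ne},\\
a^{\ne};b^{\ne}&=(ab)^=\vee(ab)^{\ne}, & a^{\gets};b^{\to}&=(ab)^=\vee(a0'b)^{\ne},\\
a^{\to};b^=&=(ab)^{\to}, & a^{\to};b^{\ne}&=(0'ab)^{\to},\\
0'_Z;a^{\to}&=(1a)^{\to}, & 0'_Z;0'_Z&=1'_Z\vee0'_Z.
\end{aligned}$$
The product $a^\to;b^\gets$ includes $1'_Z$ if $ab\wedge1'\ne0$, includes $0'_Z$ if $ab\ne0$, and includes nothing else. The atom $1'_Z$ is a left identity for $1'_Z$, $0'_Z$ and $a^\to$. Include the converses of these rules. All other products of atoms are $0$.

**Lemma 9.** If $\Delta$ has a finite standard solution, then $\mathfrak D$ has a finite representation in the full signature.

*Proof.* Represent $\mathfrak B$ on $Y$ as above, with $B=I\times A$ and $I$ large. We find a set $Z$ of permutations of $Y$ such that:

- **(Z1)** Every ordered pair of distinct points is sent to every such pair by some member of $Z$.
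- **(Z2)** For distinct $z,z'\in Z$ and every atom $a$ of $\mathfrak B$, some $s\in Y$ has $(z(s),z'(s))\in a$.

Fix $i\in I\setminus\{0\}$. Each set $\{k,k+i\}\times A$ is a union of $E_u$-classes for every $u$. Collect all these classes into one block of $Y$. This partitions $Y$ into $|I|/2$ blocks, of a size $b$ independent of $I$. Every atom of $\mathfrak A_\Delta$ meets $\{0,i\}\times A$, so each block contains a pair from every atom of $\mathfrak B$.

For each of the at most $|Y|^4$ requirements in (Z1), independently choose a uniformly random permutation preserving each block. For two such permutations and a fixed atom, each block independently contains a witness to (Z2) with probability at least $b^{-2}$. The probability of fewer than nine witnesses is exponentially small in $|I|$. There are only polynomially many pairs of permutations. So for large $I$ we can arrange nine witnesses for every pair and every atom.

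Now change each permutation at no more than four arguments to meet its requirement in (Z1). For each pair and atom, at least one witness survives. This gives $Z$.

Take as base the disjoint union of $Y\times Y$ and $Z$. Interpret the atoms as follows:

- $a^=$ relates $(y,s)$ to $(y',s')$ when $(y,y')\in a$ and $s=s'$. The relation $a^{\ne}$ is the same with $s\ne s'$.
- $a^\to$ relates $z$ to $(y,s)$ when $(z(s),y)\in a$.
- $a^\gets$ relates $(y,s)$ to $z$ when $(y,z(s))\in a$.
- $1'_Z$ and $0'_Z$ are equality and inequality on $Z$.

These nonempty relations partition the square of the base. The rules for $a^\gets;b^\to$ and $0'_Z;a^\to$ follow from (Z1). The rule for $a^\to;b^\gets$ follows from (Z2). The remaining rules follow from the definitions, since each $z$ is a bijection and $|Y|,|Z|\ge3$. ∎

**Lemma 10.** If $\mathfrak D$ has a finite $\{\wedge,;\}$-representation, then $\Delta$ has a finite solution.

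*Proof.* Put
$$e=(1')^=,\quad K_1=(1')^=\vee(1')^{\ne},\quad K_2=1^=,\quad K=1^=\vee1^{\ne},\quad P=(1')^\to,\quad P'=(1')^\gets.$$
The table shows that $e,K_1,K_2$ are idempotent and that, for $i=1,2$,
$$K_1\wedge K_2=(P';P)\wedge K_i=e,\qquad K_2;K_1=K,\qquad P;K_i=1^\to,\qquad K_i;P'=1^\gets.$$

If $R;R=R$ on a finite set and $(x,y)\in R$, then some $m$ satisfies $xRmRmRy$: take a repeated point on a long $R$-path from $x$ to $y$. Apply this to a pair in $1'_Z\setminus0$. Since $0$ is absorbing, we obtain $z$ with $(z,z)\in1'_Z\setminus0$. Let
$$X=\{p:(z,p)\in1^\to,\ (p,p)\in e,\ (p,z)\in1^\gets\}.$$
This is nonempty because $1'_Z\le P;e;P'$. Every pair in $X^2$ lies in $K$. None lies in $0$, since that would put $(z,z)$ in $0$.

For $c,c'\le K$ we have $c;e=c$ and $e;c'=c'$. So a witness for $c;c'$ between points of $X$ can be chosen with an $e$-loop. It then lies in $X$, since $1^\to;K=1^\to$ and $K;1^\gets=1^\gets$. Thus restriction to $X$ preserves $0,\wedge,;$ on elements below $K$. In the same way, witnesses for $P;K_i$ from $z$ to $X$, and for $K_i;P'$ from $X$ to $z$, can be chosen in $X$.

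The relations $K_i$ give preorders $\le_i$ on $X$. Put $S^+=\{p\in X:(z,p)\in P\}$ and $S^-=\{p\in X:(p,z)\in P'\}$. The displayed identities and $e;P'=P'$ give:

1. For each $i$, every point is $\le_i$-below a member of $S^-$ and $\le_i$-above a member of $S^+$.
2. For $x\in S^-$ and $y\in S^+$, we have $x\le_1y\iff x\le_2y$.
3. If $x\le_1x'$, $x\le_2x'$ and $x'\in S^-$, then $x\in S^-$.
4. For all $p,q\in X$, some $x\in X$ has $p\le_2x\le_1q$.

We show that $\le_1$ is symmetric. Let $p$ be $\le_1$-maximal. By (1), choose $x\in S^-$ with $p\le_1x$, and then a $\le_2$-maximal point $x'$ of $X$ with $x\le_2x'$ and $x'\in S^-$. Choose a $\le_1$-minimal $m\le_1x'$. By (4), choose $x''$ with $x'\le_2x''\le_1m$.

Maximality gives $x''\le_2x'$. Also $x''\le_1x'$, so $x''\in S^-$ by (3). Choose $y\in S^+$ with $y\le_1x''$. Minimality of $m$ gives $x''\le_1y$, and hence $x''\le_2y$ by (2). Therefore $x\le_2y$, and (2) gives
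$$p\le_1x\le_1y\le_1m.$$
So every maximal point is minimal. A finite preorder with this property is symmetric.

The map $a\mapsto a^=\vee a^{\ne}$ from $\mathfrak B$ preserves $0,\wedge,;$ and sends $1'$ to $K_1$. We have shown that $K_1$ is an equivalence relation on $X$. Passing to $X/K_1$ gives a map to which Lemma 8 applies. ∎

For every $\tau\supseteq\{\wedge,;\}$, Lemmas 4, 9 and 10 show that the $\tau$-reduct of $\mathfrak D$ has a finite representation exactly when $W\ne1$ in some finite quotient. **This completes the proof of Theorem 2.**

The *demonic meet* $R\sqcap S$ agrees with $R\cap S$ on the common domain of $R$ and $S$, and with $R\cup S$ elsewhere. It is defined when $\operatorname{dom}(R\cap S)=\operatorname{dom}R\cap\operatorname{dom}S$.

**Corollary 11.** $\mathrm{FinRep}(\sqcap,;)$ is undecidable.

*Proof.* We use the transfer argument of [10, Section V]. In a $\{\sqcap,;\}$-representation of the $\{\wedge,;\}$-reduct of $\mathfrak D$, the equations $0\sqcap a=0$ and $a;0=0$ force all domains to be equal. Thus $\sqcap$ is intersection.

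Conversely, given a $\{\cap,;\}$-representation, add one new point, and add to every relation all pairs ending at that point. Intersection and composition are preserved, and all the relations become total. So intersection agrees with $\sqcap$. ∎

## 7. Union and demonic join

We prove Theorem 3. Union can express a conjunction of *negative* facts: if $c\subseteq a\cup b$, then a pair outside both $a$ and $b$ is outside $c$. We use this to run a computation on the pairs missing from relations.

### 7.1 Grid programs

A *grid program* has finitely many binary predicates, including $\mathsf{Start}$ and $\mathsf{Fail}$, and finitely many rules of the forms
$$P(m,n)\to Q(m^+,n),\qquad P(m,n)\to Q(m,n^+),\qquad P(m,n)\wedge P'(m,n)\to Q(m,n).$$
We allow $P=P'$. A *model* satisfies the rules, with $\mathsf{Start}(0,0)$ true and $\mathsf{Fail}$ empty. Its index set is either $\mathbb N$, with $m^+=m+1$, or $\{0,\ldots,N\}$, with $m^+=\min(m+1,N)$.

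**Lemma 12.** From a Turing machine $M$ one can compute a grid program that has a finite model if $M$ accepts the empty input, and has no model on $\mathbb N$ if $M$ rejects it.

*Proof.* Make $M$ erase its tape before accepting. Regard it as a radius-one cellular automaton in which the accepting head disappears. Shift the configuration one place right at each step, and group the cells in pairs. Each new letter then depends on two adjacent old letters, through a function $\varphi$ with $\varphi(b,b)=b$ for the blank letter $b$.

Add a start letter $\sigma$, with $\varphi(\sigma,b)$ the pair of cells holding the initial configuration. The computation is then the array
$$c(0,0)=\sigma,\qquad c(m,0)=c(0,m)=b\quad(m\ge1),$$
$$c(m+1,n+1)=\varphi\bigl(c(m,n),c(m,n+1)\bigr).$$

Use predicates $\mathsf{Row}$, $\mathsf{Col}$, and $P_a,P'_a,P''_a$ for each letter $a$. Let each of $\mathsf{Start}(m,n)$ and $\mathsf{Row}(m,n)$ imply $\mathsf{Row}(m,n^+)$. Let each of $\mathsf{Start}(m,n)$ and $\mathsf{Col}(m,n)$ imply $\mathsf{Col}(m^+,n)$. Add the following rules, where omitted arguments are $(m,n)$:
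$$\mathsf{Start}\to P_\sigma,\qquad\mathsf{Row}\to P_b,\qquad\mathsf{Col}\to P_b,$$
$$P_a\to P'_a(m^+,n),\qquad P'_a\to P''_a(m,n^+),\qquad P''_a\wedge P'_{a'}\to P_{\varphi(a,a')}.$$
Finally add $P_a\to\mathsf{Fail}$ for every letter containing the rejecting state.

In the least interpretation on $\mathbb N$ containing $\mathsf{Start}(0,0)$ and closed under the rules, $P_a$ holds exactly where $c=a$. So rejection excludes a model. After acceptance, $\mathsf{Fail}$ is empty and only finitely many entries of $c$ are nonblank. For large $N$, every predicate then has the same value at $(m,n)$ as at $(\min(m,N),\min(n,N))$. Restriction gives a finite model. ∎

### 7.2 Encoding a program

Write $\vee$ for $\cup$ if $\cup\in\tau$, and for $\sqcup$ otherwise. Write composition as juxtaposition, and $a\le b$ for $a\vee b=b$.

A $\tau$-structure *encodes* a program if it has elements
$$z,\ s,\ t,\ u,\ u',\ i_0,\ i,\ i',\ o_0,\ o,\ o',\quad\text{and }\overline P\text{ for each predicate }P,$$
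satisfying the following conditions.

- **(E1)** $i_0uo_0\not\le z$ and $u\le sut$.
- **(E2)** $i_0\le i$, $\ is\le i\vee i'$, and $i'u(o\vee o')\le z$.
- **(E3)** $o_0\le o$, $\ to\le o\vee o'$, and $(i\vee i')uo'\le z$.
- **(E4)** $iu'o\le z$, $\ su\le u\vee u'$, and $ut\le u\vee u'$.
- **(E5)** $i_0\overline{\mathsf{Start}}\,o_0\le z$ and $u\le\overline{\mathsf{Fail}}$.
- **(E6)** For the rules of the three forms, respectively,
$$s\overline Q\le\overline P\vee u',\qquad\overline Qt\le\overline P\vee u',\qquad\overline Q\le\overline P\vee\overline{P'}.$$
- **(E7)** $z\le a$ and $az=z$ for every $a$ generated by the listed elements under $\vee$ and composition.

**Lemma 13.** In any representation of a structure encoding a program, there are points $x_m,y_n$, for $m,n\in\mathbb N$, such that
$$P(m,n)\iff(x_m,y_n)\notin\overline P$$
defines a model on $\mathbb N$.

*Proof.* If $\vee$ is demonic join, (E7) gives $\operatorname{dom}a\subseteq\operatorname{dom}z\subseteq\operatorname{dom}a$ for all generated elements $a$. So in either case $\vee$ is union on these elements.

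Choose $(\alpha,\beta)\in i_0uo_0\setminus z$, with intermediate points $x_0,y_0$. We construct points satisfying
$$(\alpha,x_k)\in i,\qquad(x_k,y_k)\in u,\qquad(y_k,\beta)\in o.$$
Given $x_k,y_k$, use $u\le sut$ to find $x_k\,s\,x_{k+1}\,u\,y_{k+1}\,t\,y_k$. Then $(\alpha,x_{k+1})\in i\cup i'$ and $(y_{k+1},\beta)\in o\cup o'$. Since $(\alpha,\beta)\notin z$, (E2) and (E3) exclude $i'$ and $o'$. This completes the induction.

By (E4), no pair $(x_m,y_n)$ lies in $u'$. Starting from $(x_k,y_k)\in u$ with $k=\max(m,n)$, the other parts of (E4) let us decrease either index. Hence every $(x_m,y_n)$ lies in $u$. Now (E5) makes $\mathsf{Start}(0,0)$ true and $\mathsf{Fail}$ empty, and (E6) gives the contrapositives of the rules. ∎

**Lemma 14.** From a program one can compute a number $N_0$ with this property. If the program has a model, it is encoded by a representable $\tau$-structure with at most $N_0$ elements. If the model is finite, the representation can be taken finite.

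*Proof.* Take distinct points $\alpha,\beta,\ell,r$ and $x_m,y_m$, where $m$ ranges over the index set of the model. Let $L_0=\{x_m\}$, $R_0=\{y_m\}$, $L=L_0\cup\{\ell\}$ and $R=R_0\cup\{r\}$. Define
$$\begin{gathered}
s=\{(x_m,x_{m^+})\}\cup(L\times\{\ell\})\cup(\{\ell\}\times L),\\
t=\{(y_{n^+},y_n)\}\cup(R\times\{r\})\cup(\{r\}\times R),\\
i_0=\{(\alpha,x_0)\},\qquad i=\{\alpha\}\times L_0,\qquad i'=\{(\alpha,\ell)\},\\
o_0=\{(y_0,\beta)\},\qquad o=R_0\times\{\beta\},\qquad o'=\{(r,\beta)\},\\
z=\emptyset,\qquad u=L_0\times R_0,\qquad u'=(L\times R)\setminus u,\\
\overline P=\{(x_m,y_n):P(m,n)\text{ is false}\}.
\end{gathered}$$
With union as join, (E1)–(E5) and (E7) follow directly. For (E6), pairs in $L_0\times R_0$ are handled by the corresponding rule, and all other pairs on the left lie in $u'$.

The points $\ell$ and $r$ ensure that $s^2=s^3=L\times L$ and $t^2=t^3=R\times R$. A nonempty product of generators consists, in order, of:

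- at most one of $i_0,i,i'$;
- a power of $s$, possibly absent;
- at most one of $u,u',\overline P$;
- a power of $t$, possibly absent;
- at most one of $o_0,o,o'$.

It therefore equals a product of at most seven generators. If there are $k$ generators, the semigroup $S$ they generate has at most $(k+1)^7$ elements, *whatever the size of the model*.

Add two new points $\top,\bot$, call the enlarged base $X$, and put
$$\widetilde a=a\cup(\{\top\}\times X)\cup(X\times\{\bot\}).$$
The map $a\mapsto\widetilde a$ is injective and preserves union and composition. Composing $\widetilde a$ with the converse of $\widetilde b$, in either order, gives $X^2$.

Let $\mathcal S$ consist of all unions, including the empty union, of the following relations: $\widetilde a$ for $a\in S$, their converses, the identity, and $X^2$. It has at most
$$N_0=2^{2(k+1)^7+2}$$
members. It is closed under union, composition and converse. Since it is finite and contains the identity, it is also closed under reflexive-transitive closure.

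Every nonempty member has domain and range $X$. So domain, range and antidomain take only the values $\emptyset$ and the identity. Demonic join equals union on nonempty members, and is empty if either argument is empty. Thus $\mathcal S$ is a $\tau$-structure of relations, and the images of the generators satisfy (E1)–(E7). ∎

**Proof of Theorem 3.** Suppose $\mathcal K$ is a decidable class as in the statement. Given $M$, compute its program and $N_0$. By finite search, decide whether some member of $\mathcal K$ with at most $N_0$ elements encodes the program.

If $M$ accepts, the answer is yes, by Lemmas 12 and 14. If $M$ rejects, the answer is no, by Lemmas 12 and 13. This contradicts the recursive inseparability of the accepting and rejecting machines.

For an explicit failure of the FRP, take the program
$$\mathsf{Start}\to\mathsf{Eq},\qquad\mathsf{Eq}\to\mathsf{Next}(m^+,n),\qquad\mathsf{Next}\to\mathsf{Eq}(m,n^+),$$
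$$\mathsf{Eq}\to\mathsf{Gt}(m^+,n),\qquad\mathsf{Gt}\to\mathsf{Gt}(m^+,n),\qquad\mathsf{Eq}\wedge\mathsf{Gt}\to\mathsf{Fail}.$$
It has a model on $\mathbb N$ in which $\mathsf{Eq}$, $\mathsf{Next}$ and $\mathsf{Gt}$ mean $m=n$, $m=n+1$ and $m>n$. Lemma 14 gives a finite representable structure encoding it.

In any representation of this structure, take the points of Lemma 13. For $m<m'$ the rules force $\mathsf{Eq}(m,m)$ and $\mathsf{Gt}(m',m)$. If $x_m=x_{m'}$, then $\mathsf{Gt}(m,m)$ also holds, and hence $\mathsf{Fail}(m,m)$. This is impossible. So the points $x_m$ are distinct, and every representation is infinite. ∎
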